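\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\rd}{\mathrm{d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}

\begin{document}

\title[Brownian motion of a scatterer in a planar gas]{Brownian motion of a scatterer\\ moved by a planar ideal gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

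\begin{abstract}
A hard disc moves in the plane under elastic collisions with an infinite ideal gas in equilibrium. We prove that for every density of the gas, and every sufficiently large but fixed mass of the disc, the diffusively rescaled trajectory converges to a nondegenerate Brownian motion. The dynamics is Newtonian, all recollisions are kept, and no parameter is scaled with time. The result follows from a theorem on loss of memory, which is proved by coupling and an induction on time scales.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Stenlund, Young and Zhang \cite{SYZ} motivate their work on billiards with moving scatterers by a picture in two dimensions: heavy convex bodies drift slowly under the impacts of many light particles which do not interact with each other. In their theorems the motion of the bodies is prescribed, and a passive light particle is shown to forget its initial distribution. The picture raises a second question. If the scatterer really is moved by the gas, does \emph{it} forget its past, and how does it move over long times?

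For one disc in an infinite gas this is the planar \emph{Rayleigh gas}, a standard mechanical model of Brownian motion. Diffusive behavior at fixed mass and density has long been expected; see \cite{ST87,Spohn,BGST}. The obstacle is memory. The disc can catch up with a particle that it has hit before, after any length of time. It also leaves holes in the gas, since no new particle can arrive along a path that it has already blocked. The purpose of this paper is to prove the diffusive limit for a heavy disc of fixed mass.

\subsection{Main results and issues}
We prove two theorems. The first says that the position of the disc satisfies an invariance principle, with a finite and positive diffusion constant and a polynomial error bound. The second says that two discs with independent pasts can be coupled so that, over a time $T$, they perform the same motion apart from interruptions of total length $T^\alpha$. The exponent $\alpha$ is as small as we please if the disc is heavy enough.

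Two issues arise. The first is that the time tends to infinity while the mass is fixed. Every unlikely situation then occurs: the disc will at times be faster than the gas, or be surrounded by a cloud of particles that outweighs it. We have to show that such situations do not last, although the dynamics during them is deterministic and out of reach of perturbation theory.

The second issue is specific to the plane. In dimension $d$, the free paths that meet the disc at two times $t$ apart have measure $O(t^{-d})$. For $d=2$ this allows every dyadic time scale to contribute equally to the interaction between past and future, and the sum over scales diverges. We shall not try to make that interaction small. We show instead that the future avoids the past with a probability that is at least a small negative power of $T$. This uses the fact that planar Brownian motion rarely visits a given small set, and so it uses the theorem being proved, on shorter time scales.

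\subsection{Relevant works}
Holley \cite{Holley} and D\"urr, Goldstein and Lebowitz \cite{DGL} derived the Ornstein--Uhlenbeck process from the Rayleigh gas in a limit in which the mass ratio diverges and recollisions become negligible. At fixed parameters, Spitzer \cite{Spitzer} proved the Brownian limit on the line for equal masses. Sinai and Soloveichik \cite{SS} and Sz\'asz and T\'oth \cite{ST86} obtained diffusive bounds on the line for other masses. In higher dimensions, Erd\H{o}s and Tuyen \cite{ET} proved ergodic properties for a body confined by a semipermeable barrier.

More recent derivations of diffusion from mechanics include \cite{BGS16,BGS18,MS} at vanishing density, the theorem of Lutsko and T\'oth \cite{LT} on the random Lorentz gas beyond the kinetic time scale, and that of Bodineau and Le~Bris \cite{BL} on a mean field model in dimension at least four. Chernov and Dolgopyat \cite{CD} treat a heavy disc driven by one light particle in a dispersing billiard. In each of these works a parameter of the system is scaled together with time. To our knowledge, no diffusive limit at fixed parameters was known for the planar Rayleigh gas.

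Several of our tools have earlier sources. Regarding distant incoming particles as a noise is the point of view of \cite{GLR}. The use of a forward and a backward martingale is due to Lyons and Zheng \cite{LZ}. Poincar\'e inequalities with an error term are studied in \cite{RW}. Couplings that restart after each failure are standard for chains with infinite memory \cite{BFG}, and induction on scales is a familiar method for walks in random environments \cite{BK}.

\subsection{About the exposition}
Section~\ref{sec:statements} defines the model and states the results. They follow from Theorem~\ref{thm:step}, which is the step of the induction. Sections~\ref{sec:prelI} and~\ref{sec:prelII} collect facts about the equilibrium gas and bounds on the displacement. Section~\ref{sec:synopsis} outlines the proof of Theorem~\ref{thm:step}, Section~\ref{sec:ingredients} supplies its three main ingredients, and Section~\ref{sec:proof} carries out the coupling. The invariance principle is deduced in Section~\ref{sec:completion}. Three preliminary lemmas are proved in the Appendix.

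\section{Precise statement of main results}\label{sec:statements}

\subsection{Setup}
The disc has radius $1$ and mass $M$. The gas consists of point particles of mass $1$, and has density $\rho>0$ and temperature $1$. Let $\gamma$ and $\gamma_M$ be the centered Gaussian densities on $\IR^2$ with covariances $I$ and $M^{-1}I$. Seen from the center of the disc, a particle is a point $\ell=(x,v)$ of
\[
X=\{(x,v)\in\IR^2\times\IR^2:\ |x|\ge1\},\qquad\text{and we put}\qquad \rd\mu=\rho\,\gamma(v)\,\rd x\,\rd v .
\]
A state is a pair $\omega=(V,\xi)$, where $V$ is the velocity of the disc and $\xi$ is a configuration in $X$. Under the equilibrium measure $\IP$, the velocity $V$ has density $\gamma_M$ and $\xi$ is an independent Poisson process of intensity $\mu$.

All motion is free between collisions. When a particle reaches the point $n$ of the unit circle with relative normal speed $r=(V^--v^-)\cdot n>0$, the velocities become
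\begin{equation}\label{eq:rule}
V^+=V^--\frac{2r}{M+1}\,n,\qquad v^+=v^-+\frac{2Mr}{M+1}\,n .
\end{equation}
This defines a flow $S_t$ which preserves $\IP$ (Lemma~\ref{lem:flux}). We write $V(t)$ for the velocity of the disc and $Q(t)=\int_0^tV(s)\,\rd s$ for its position, $t\in\IR$. The \emph{free path} of $\ell=(x,v)$ is $t\mapsto x+tv$. By time reversal and reflection in the origin, the processes $V(t)$ and $V(-t)$ have the same law.

A particle is \emph{known} at time $t$ if it has collided during $(-\infty,t]$. The \emph{history} at time $t$ consists of $(V(s))_{s\le t}$ and the present states of the known particles. It determines all earlier histories, and generates a $\sigma$-algebra $\cF_t$. We measure memory by
\[
W(T)=\Bigl(\IE\,\mathcal W_T\bigl(\mathrm{Law}(Q\mid\cF_0),\,\mathrm{Law}(Q)\bigr)^2\Bigr)^{1/2},
\]
where $\mathcal W_T$ is the quadratic Wasserstein distance for the supremum norm on $[0,T]$.

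\subsection{Main results}

\begin{thm}\label{thm:BM}
For every $\rho>0$ there is $M_0$ such that the following holds for each fixed $M\ge M_0$. The limit
\[
D=\lim_{t\to\infty}\frac{\IE|Q(t)|^2}{4t}
\]
exists, and $0<D<\infty$. As $t\to\infty$, the process $(t^{-1/2}Q(ts))_{s\ge0}$ converges in law to the planar Brownian motion with covariance $2DsI$. The convergence holds under $\IP$ and under every initial law that is absolutely continuous with respect to $\IP$.

Moreover, for each large $t$ there is such a Brownian motion $B$, defined on an extension of the probability space and independent of $\cF_0$, with
\[
\IP\Bigl(\,\sup_{0\le s\le t}|Q(s)-B(s)|>t^{0.45}\Bigr)\le t^{-1/100}.
\]
\end{thm}

\begin{thm}\label{thm:memory}
For every $\rho>0$ and $\alpha\in(0,\frac1{10}]$ there are $M_0$ and $\beta$ such that the following holds for $M\ge M_0$ and $T\ge M^\beta$. Two equilibrium systems with independent histories at time $0$ can be coupled so that, with probability at least $1-T^{-10}$, the following is true. After finitely many intervals of total length at most $T^\alpha$ are cut out of the positive time axis of each system, the two velocity paths coincide on $[0,T]$. Furthermore,
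\[
W(T)\le T^\alpha .
\]
\end{thm}

In this coupling each system, given both initial histories, evolves according to its conditional law given its own history. We have not optimized the exponents, and the value of $M_0$ given by the proof is very large. We make no claim about light discs.

\subsection{Main technical result}
Let $t_*$ be the least power of $2$ that is at least $\exp(M^{1/50})$. For $U\ge2$ consider the statement
\[
\mathbf H(U):\qquad W(b)\le b^{1/10}\quad\text{whenever}\quad \sqrt{t_*}\le b\le U^{3/4}.
\]

\begin{thm}\label{thm:step}
For every $\rho>0$ and $\alpha\in(0,\frac1{10}]$ there are $M_0$ and $\beta$ such that, if $M\ge M_0$, $T\ge M^\beta$ and $\mathbf H(T)$ holds, then the conclusions of Theorem~\ref{thm:memory} hold for this $T$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:memory} assuming Theorem~\ref{thm:step}]
Increase $M_0$ so that $M^\beta\le\sqrt{t_*}$. For $T\le\sqrt{t_*}$ the hypothesis $\mathbf H(T)$ is vacuous. If the conclusion is known on $[M^\beta,T']$, then $\mathbf H(T)$ holds for all $T\le2T'$, because $T^{3/4}\le T'$. The conclusion therefore extends to $[M^\beta,2T']$.
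\end{proof}

\noindent\textbf{Standing Hypothesis.} From now on $\rho$ and $\alpha$ are fixed, and
\[
\delta=\alpha/100\le10^{-3},\qquad \theta=M^{-1/4},\qquad \kappa=M^{1/400}.
\]
Constants $c,C>0$ depend only on $\rho$ and $\delta$, and \emph{never on $M$}. The exponent $\beta\ge2/\delta$ is large in terms of $\rho$ and $\delta$, and $M$ is large in terms of $\rho$, $\delta$ and $\beta$.

\section{Preliminaries I: The equilibrium gas}\label{sec:prelI}

\subsection{Poisson calculus and the collision rate}
Write $D_\ell f(\omega)=f(\omega+\ell)-f(\omega)$, where $\omega+\ell$ is the state with the particle $\ell$ added. We use the Mecke formula and the Poincar\'e inequality \cite{LP}:
\[
\IE\sum_{\ell\in\xi}H(\omega-\ell,\ell)=\IE\int H(\omega,\ell)\,\rd\mu(\ell),\qquad
\IE\operatorname{Var}(f\mid V,\xi\setminus\Lambda)\le\IE\int_\Lambda|D_\ell f|^2\,\rd\mu(\ell).
\]
If $0\le Y\le1$ and $T\ge2$, then the Poisson tail bound for the number $\xi(\Lambda)$ of particles in $\Lambda$ gives
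\begin{equation}\label{eq:weight}
\IE[\xi(\Lambda)Y]\le C(1+\mu(\Lambda))\log T\,\bigl(\IE Y+T^{-50}\bigr).
\end{equation}
The incoming and outgoing fluxes are
\[
\rd\lambda_V^-=\rho\,((V-v)\cdot n)_+\,\gamma(v)\,\rd n\,\rd v,\qquad
\rd\lambda_V^+=\rho\,((v-V)\cdot n)_+\,\gamma(v)\,\rd n\,\rd v .
\]
At a collision, $\xi'$ denotes the configuration of all particles except the colliding one.

\begin{lem}\label{lem:flux}
The flow is almost surely defined for all times, has finitely many collisions in bounded intervals, and preserves $\IP$. For $H\ge0$ and either sign,
\begin{equation}\label{eq:flux}
\IE\sum_{\text{collisions at }s\in(0,t]}H(s,V^\pm,\xi',n,v^\pm)=\int_0^t\IE\int H(s,V,\xi,n,v)\,\rd\lambda_V^\pm\,\rd s .
\end{equation}
For every $K>0$,
\begin{equation}\label{eq:speed}
\IP\Bigl(\,\sup_{|s|\le t}|V(s)|>K\Bigr)\le C(1+t)\,e^{-MK^2/4}.
\end{equation}
\end{lem}

\subsection{The gas given the history}
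The \emph{shadow} of the history at time $0$ is
\[
Z=\{(x,v)\in X:\ |x-sv-Q(-s)|\le1\text{ for some }s>0\}.
\]
The shadow at other times is defined by shifting.

\begin{lem}\label{lem:markov}
Given the history at a finite stopping time, the unknown particles form a Poisson process with intensity $\mu$ on the complement of the shadow. Collisions with unknown particles have predictable intensity $\one_{\{(n,v)\notin Z\}}\,\rd\lambda_V^-$, where $Z$ is the current shadow. Both statements remain true if the history and the shadow are recorded from time $0$ only.
\end{lem}

\subsection{Galilean transformations}
Fix a smooth probability density supported in the unit disc. A \emph{bump} is a copy $\nu$ of it, rescaled to radius $\frac1{2(M+1)}$ and centered within distance $\frac7{M+1}$ of the origin. Let $\IP_\nu$ be the law under which $V$ has density $\nu$ and $\xi$ is an independent Poisson process of intensity $\mu$. Then
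\begin{equation}\label{eq:bump}
\IP_\nu\le CM\,\IP .
\end{equation}

\begin{lem}\label{lem:boost}
Let $t\ge M^2$ and $u\in\IR^2$. Under $\IP$, and under $\IP_\nu$ for any bump $\nu$, the laws of $(V(s))_{0\le s\le t}$ and $(V(s)+u)_{0\le s\le t}$ differ by at most $C|u|\sqrt t$ in total variation.
\end{lem}

Taking $|u|=c/\sqrt t$ with $c$ small, we see that the laws of $Q(t)$ and $Q(t)+ut$ differ by at most $\frac12$. Hence
\begin{equation}\label{eq:lower}
\|Q(t)\|_2\ge c\sqrt t\qquad(t\ge M^2).
\end{equation}

\section{Preliminaries II: Bounds on the displacement}\label{sec:prelII}

\subsection{Fast particles}\label{sec:fast}
For $K>0$ let
\[
\Out_K=\{(x,v):\ |x+tv|>1+Kt\text{ for all }t>0\},\qquad \In_K=\{(x,v):\ (x,-v)\in\Out_K\}.
\]
Particles in these sets have speed at least $K$. A particle whose radial velocity $v\cdot x/|x|$ exceeds $K$ lies in $\Out_K$, and one whose radial velocity is below $-K$ lies in $\In_K$. The triangle inequality gives the following fact.

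\begin{itemize}
\item[(F)] If $|V|\le K$ on $[0,t]$, then the particles that start in $\Out_K$ stay in $\Out_K$ and do not collide during $(0,t]$. Adding or removing such particles does not change the rest of the evolution. The same holds for $\In_K$ in backward time.
\end{itemize}

A \emph{$K$-strike} is a collision with $r\in[3K,4K]$. Equivalently, the jump $z=V^+-V^-$ lies in
\[
A_K=\{3\ve\le|z|\le4\ve\},\qquad \ve=2K/(M+1).
\]
If $|V^-|\le K$, the particle arrives in $\In_K$, and if $|V^+|\le K$ it leaves in $\Out_K$. In terms of $z$, the incoming flux of $K$-strikes is $k(V,z)\,\rd z$, where
\begin{equation}\label{eq:k}
k(V,z)=\frac{\rho\,(M+1)^2}{4\sqrt{2\pi}}\,e^{-(V\cdot n-r)^2/2},\qquad n=-\frac z{|z|},\quad r=\frac{M+1}2|z| .
\end{equation}
The total flux of $K$-strikes, incoming or outgoing, is at most $CK^2$. Conservation of energy gives
\begin{equation}\label{eq:balance}
\gamma_M(V)\,k(V,z)=\gamma_M(V+z)\,k(V+z,-z).
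\end{equation}

\subsection{Forward and backward martingales}

\begin{lem}\label{lem:LZ}
Let $\psi(V)$ be a coordinate of $V$, or $|V|^2-2/M$. For $K\ge1$, $t\ge1$ and $p\ge2$,
\[
\Bigl\|\one_{\{|V|\le K\text{ on }[0,t]\}}\ \sup_{s\le t}\Bigl|\int_0^s\psi(V(s'))\,\rd s'\Bigr|\,\Bigr\|_p\le C_p\,e^{19K^2}\sqrt t .
\]
\end{lem}

\begin{proof}
Let $\tau$ be the first time $s\ge0$ with $|V(s)|>K$. By (F), for a $K$-strike at a time $s$, the event $\{s\le\tau\}$, and on this event the path on $[0,s)$, can be computed from the backward evolution of $(V^-,\xi')$. So \eqref{eq:flux} shows that up to time $\tau$, in the filtration generated by $(V(s))_{s\ge0}$, the jumps in $A_K$ have intensity $k(V,z)\,\rd z$.

We have $\psi\gamma_M=-M^{-1}\operatorname{div}(b\gamma_M)$, where the vector field $b(V)$ is a coordinate vector or $V$ itself. Choose a smooth probability density $\chi$ supported in $A_K$, with $\chi\le C\ve^{-2}$ and $|\nabla\chi|\le C\ve^{-3}$. Put
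\[
G(V,z)=\frac{\psi(V)\chi(z)+M^{-1}b(V)\cdot\nabla\chi(z)}{k(V,z)} .
\]
By \eqref{eq:k}, $|G|\le Ce^{18K^2}$ for $|V|\le2K$. Clearly $\int k(V,z)G(V,z)\,\rd z=\psi(V)$, while by \eqref{eq:balance}
\[
\int k(V,-z)\,G(V-z,z)\,\rd z=\frac1{M\gamma_M(V)}\int\operatorname{div}_z\bigl[(b\gamma_M)(V-z)\,\chi(z)\bigr]\,\rd z=0 .
\]

Let $J_s$ be the sum of $G(V^-,V^+-V^-)$ over the collisions in $(0,s]$. By the first identity, $J_s-\int_0^s\psi$, stopped at $\tau$, is a martingale $\cM_s$. The reversed process $V(t-s)$ has the same law as $V(s)$. By the second identity, $J_t-J_{t-s}$, made right continuous and stopped when the reversed speed first exceeds $K$, is a martingale $\cM'_s$ in the reversed filtration.

Both martingales have jumps at most $Ce^{18K^2}$, occurring at rate at most $CK^2$. By the Burkholder--Rosenthal inequality their suprema on $[0,t]$ have $L^p$ norms at most $C_pe^{19K^2}\sqrt t$. On the event in the statement, $\int_0^s\psi=\cM'_t-\cM'_{t-s}-\cM_s$ for all but finitely many $s$.
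\end{proof}

\begin{cor}\label{cor:LZ}
Let $Q^*(t)=\sup_{0\le s\le t}|Q(s)|$.
\begin{itemize}
\item[(a)] $\|Q^*(t)\|_4\le Ct^{0.501}$ for $t\ge2$, and $\|Q^*(t)\|_4\le C\sqrt t$ for $2\le t\le t_*$.
\item[(b)] For $t\ge M^2$, with probability at least $1-t^{-2/\delta}$ we have $Q^*(t)\le\frac12t^{0.51}$ and $\int_0^t|V|^2\le\theta^2t$.
\end{itemize}
\end{cor}

\begin{proof}
Take $K^2=\max\{1,20\log t/(\delta M)\}$. By \eqref{eq:speed} the speed exceeds $K$ during $[0,t]$ with probability at most $Ct^{1-5/\delta}$. This event contributes $O(1)$ to (a), since $\|Q^*(t)\|_8\le Ct$. Next, $e^{19K^2}\le e^{19}t^{380/(\delta M)}$. This is at most $Ct^{0.001}$, and at most $C$ if $t\le t_*$. Now (a) is Lemma~\ref{lem:LZ} with $p=4$. For (b) use $p=1000/\delta$ and Markov's inequality, noting that $(\theta^2-2/M)t\ge\frac12t^{3/4}$.
\end{proof}

\subsection{From loss of memory to Brownian motion}
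Put $\sigma(b)^2=\IE|Q(b)|^2/(2b)$. Cut the positive time axis into blocks of length $b$. Given the history at the start of a block, couple the increments of $Q$ in that block optimally with a path having the unconditional law of $Q$ on $[0,b]$, using new auxiliary randomness. The paths so obtained are independent of each other and of $\cF_0$. Their concatenation $\widetilde Q$ satisfies
\begin{equation}\label{eq:blocks}
\Bigl\|\,\sup_{s\le mb}|Q(s)-\widetilde Q(s)|\,\Bigr\|_2\le m\,W(b)\qquad(m=1,2,\dots).
\end{equation}
In particular,
\begin{equation}\label{eq:doubling}
|\sigma(2b)-\sigma(b)|\le W(b)/\sqrt b .
\end{equation}

\begin{lem}\label{lem:brownian}
Let $t\ge t_*$, assume $\mathbf H(t)$, and put $b=t^{3/4}$. Then $c\le\sigma(b)\le C$. There is a planar Brownian motion $B$ with covariance $\sigma(b)^2sI$, independent of $\cF_0$, such that
\[
\IP\Bigl(\,\sup_{s\le2t}|Q(s)-B(s)|>\tfrac12t^{0.45}\Bigr)\le t^{-1/50}.
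\]
\end{lem}

\begin{proof}
The lower bound on $\sigma(b)$ is \eqref{eq:lower}. For the upper bound, halve $b$ until it is at most $t_*$, apply Corollary~\ref{cor:LZ}(a), and sum \eqref{eq:doubling}.

Let $m=\lceil2t/b\rceil$. By \eqref{eq:blocks}, $|Q-\widetilde Q|\le t^{0.44}$ on $[0,2t]$ except with probability $Ct^{-0.2}$. The steps of the walk $\widetilde Q(jb)$ are rotation invariant. Each of them can thus be realized by running a Brownian motion until it exits a disc of independent random radius. This Skorokhod embedding gives $\widetilde Q(jb)=B(\tau_1+\dots+\tau_j)$, with $B$ independent of $\cF_0$. The $\tau_i$ are independent, $\IE\tau_i=b$, and $\IE\tau_i^2\le C\,\IE|Q(b)|^4\le Cb^{2.004}$.

By Kolmogorov's inequality, $|\tau_1+\dots+\tau_j-jb|\le t^{0.89}$ for all $j\le m$, except with probability $Cmb^{2.004}t^{-1.78}\le Ct^{-0.027}$. By Corollary~\ref{cor:LZ}(a), the same bound holds for the probability that $\widetilde Q$ moves by more than $t^{0.445}$ within one of the $m$ blocks. Finally, except with probability $C/t$, all increments of $B$ over subintervals of $[0,3t]$ of length at most $2t^{0.89}$ are at most $t^{0.445}\log t$. Adding these errors proves the lemma.
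\end{proof}

\section{Theorem~\ref{thm:step}: synopsis of proof}\label{sec:synopsis}

\noindent\textbf{A. The coupling.}
Suppose two discs have the same velocity. Give them the same new Poisson gas, removing from it in each system the particles in that system's shadow. The discs move identically until one of them meets one of its own known particles, or until they meet a new particle that is present in only one system. If this happens before time $T$, we let each system run to a convenient moment, match the velocities by one collision, and try again. It is enough to show that each attempt succeeds with probability $cT^{-\delta}$, and that the waiting time between attempts is $T^{O(\delta)}$.

\medskip\noindent\textbf{B. Survival of an attempt.}
We ask the disc to remain inside a parabolic envelope. At each dyadic time scale, the chance of meeting a particle from a shadow is then small, because the disc is slow. Known particles are more dangerous. An attempt starts from a history produced by earlier failures, so we may use only properties that hold with probability $1-T^{-C}$. Such properties allow almost $\log T$ known particles inside the envelope. At a time scale $t\le t_*$ they are avoided because $M$ is large. At a time scale $t>t_*$, Lemma~\ref{lem:brownian} shows that each is hit with probability $O(1/\log t)$. This handles the scales above $T^\delta$.

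\medskip\noindent\textbf{C. Waiting for a clean state.}
For the scales below $T^\delta$ we wait until no known particle threatens the disc at all. This is essentially a local event, and we must show that it occurs soon with probability $1-T^{-C}$. By (F), the fastest particles act as a noise. We prove that a function which ignores these particles, and is nearly invariant under the flow, is nearly independent of everything close to the disc. The main step shows that it hardly depends on a nearby particle. We bounce that particle off the disc, alternately forward and backward in time, until it is fast enough to be ignored. Applied to the probability of avoiding clean states, this gives the required bound on the waiting time.

\section{Main ingredients in the proof of Theorem~\ref{thm:step}}\label{sec:ingredients}

In this section and the next, $T\ge M^\beta$ is fixed and
\[
K_1=\sqrt{200\log T},\qquad K=K_1/\sqrt M,\qquad \eta=T^{-\delta}.
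\]
Thus $e^{-MK^2/4}=e^{-K_1^2/4}=T^{-50}$. We write $a\prec a'$ if $a\le(M\log T)^Ca'$. Only finitely many exponents $C$ occur, so for large $\beta$ each factor $(M\log T)^C$ is at most $T^{\delta/2}$. The \emph{core} of a state consists of $V$ and the particles outside $\In_K\cup\Out_K$.

\subsection{A local Poincar\'e inequality for the flow}

\begin{prop}\label{prop:poincare}
Let $h$ be a function of the core with values in $[0,1]$, and put
\[
\cE=\sup_{|t|\le1}\|h\circ S_t-h\|_2^2+T^{-50}.
\]
For $R\ge2$ let $\hat h$ be the conditional expectation of $h$ given the particles with $|x|>R$. Then
\[
\|h-\hat h\|_2^2\prec R^4\,T^{5\delta}\,\cE .
\]
\end{prop}

We treat in turn the dependence of $h$ on the velocity of the disc, on a particle very close to the disc, and on the position of the disc in the gas. Let $g=\IE[h\mid\xi]$.

\begin{lem}\label{lem:velocity}
$\|h-g\|_2^2\prec T^\delta\cE$. Consequently $\|g\circ S_t-g\|_2^2\prec T^\delta\cE$ for $|t|\le1$.
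\end{lem}

\begin{proof}
For a $K$-strike at time $s\in(0,1)$ put $\omega^-=S_{-s}(V^-,\xi')$ and $\omega^+=S_{1-s}(V^+,\xi')$. Call the strike \emph{tame} if the speed is at most $K$ along these two evolutions. In that case, by (F), the particle has no other collision in $[0,1]$, lies in $\In_K$ at time $0$, and lies in $\Out_K$ at time $1$. Hence
\[
h(\omega^+)-h(\omega^-)=h(S_1\omega)-h(\omega).
\]
Tame strikes are made by distinct particles which start in $\{|x|\le1+K+|v|\}$. By \eqref{eq:flux} and \eqref{eq:speed}, the expected number of strikes that are not tame is $\prec T^{-50}$. So \eqref{eq:weight} gives $\IE\sum|h(\omega^+)-h(\omega^-)|^2\prec\cE$, the sum being over all $K$-strikes in $(0,1)$. By \eqref{eq:flux} also $\IE\sum|h(\omega^\pm)-h(V^\pm,\xi')|^2\prec\cE$. Therefore
\[
\IE\int_{A_K}k(V,z)\,|h(V+z,\xi)-h(V,\xi)|^2\,\rd z\prec\cE .
\]
Let $q(V)$ be the average over $z\in A_K$ of $\|h(V+z,\cdot)-h(V,\cdot)\|_2^2$, the norm being taken in $\xi$. For $|V|\le K$ we have $k(V,z)|A_K|\ge cK^2e^{-13K^2}\ge cM^{-1}T^{-\delta}$. Thus $\IE[q(V)\one_{\{|V|\le K\}}]\prec T^\delta\cE$.

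If $|V-V'|\le\ve/4$, the annuli $V+A_K$ and $V'+A_K$ share a disc of radius $\ve/4$. Averaging over this disc gives
\[
\|h(V,\cdot)-h(V',\cdot)\|_2^2\le C\,(q(V)+q(V')).
\]
Now let $V,V'$ be independent with density $\gamma_M$. Join them by the points $V_j=V\cos\frac{\pi j}{2J}+V'\sin\frac{\pi j}{2J}$, where $0\le j\le J=\lceil\pi(M+1)\rceil$. Each $V_j$ has density $\gamma_M$. Except with probability $CT^{-50}$ we have $|V|^2+|V'|^2\le K^2$, and then $|V_j|\le K$ and $|V_{j+1}-V_j|\le\ve/4$. Summing along this chain gives $\IE|h(V,\xi)-h(V',\xi)|^2\prec T^\delta\cE$.
\end{proof}

Let $m=\lceil400/\delta\rceil$ and $w=K/m$, and define the shell $\Sigma=\{(x,v):\ 1<|x|<1+\eta w/2\}$.

\begin{lem}\label{lem:removal}
$\IE\int_\Sigma|D_\ell g|^2\,\rd\mu(\ell)\prec T^{2\delta}\cE$.
\end{lem}

\begin{proof}
Put $F(\xi,\ell)=D_\ell g(\xi)$. For $\ell=(x,v)$ write $e=x/|x|$ and $a=v\cdot e$. If $|a|>K$ then $\ell\in\In_K\cup\Out_K$, and $F=0$. For $0\le j\le m+1$ let
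\[
\Sigma_j=\bigl\{\ell:\ jw\le|a|\le K,\ \ |x|-1<\eta\,(|a|+w/2)\bigr\},\qquad E_j=\IE\int_{\Sigma_j}F^2\,\rd\mu .
\]
Then $E_{m+1}=0$, and it suffices to bound $E_0$.

\smallskip\noindent\emph{Step 1: one bounce.}
Let $N=\lceil50/\delta\rceil$. Call $\xi$ \emph{sparse} if it has at most $N$ particles with $|x|\le1+\eta(|v|+K)$, all of speed at most $K_1$. This set of $(x,v)$ has measure $\prec\eta$, so $\xi$ fails to be sparse with probability $\prec T^{-50}$. Let $\cB_j$ be the set of $(V,\xi,\ell)$ such that
\[
\xi\text{ is sparse},\qquad\ell\in\Sigma_j,\qquad a\le0,\qquad|v|\le K_1,\qquad|V-we|\le w/10 .
\]
We claim that for such data the particle $\ell$ collides exactly once during $[0,\eta]$ in the evolution of $\omega+\ell$, that $r\le2K$ at this collision, and that at time $\eta$ it lies in $\Sigma_{j+1}\cup\Out_K$.

Until the speed of the disc first exceeds $K$, the disc interacts with at most $N+1$ particles. In the frame moving with velocity $V(0)$, the energy of this finite system is at most $2(N+1)K_1^2$. By the Cauchy--Schwarz inequality, the sum of the speeds of these particles in that frame is always at most $2(N+1)K_1$. Conservation of momentum gives
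\[
|V(t)-V(0)|\le4(N+1)K_1/M=4(N+1)K/\sqrt M\le w/10,
\]
since $M$ is large. So the speed never exceeds $K$, and $V(t)\cdot e\in[0.8w,1.2w]$ on $[0,\eta]$.

During this time the direction from the disc to $\ell$ stays within $C\eta K_1$ of $e$. Radial components of velocities therefore differ from components along $e$ by at most $C\eta K_1^2\le w/100$. Before the first collision of $\ell$, its distance from the disc decreases at a rate larger than $|a|+w/2$. Hence it collides before time $\eta$, with $r\le|a|+1.3w\le2K$. By \eqref{eq:rule}, $v^+\cdot n=(V^++V^--v^-)\cdot n$, so that $a'=v^+\cdot e\ge|a|+1.5w$. Afterwards the distance increases at a positive rate smaller than $a'-w/2$. There is thus no second collision, and the claim follows.

\smallskip\noindent\emph{Step 2: a bounce hardly changes $F$.}
Let $\widehat S$ be the map that evolves $\omega+\ell$ for time $\eta$ and keeps track of $\ell$. By the Mecke formula it preserves $\IP\otimes\mu$. If $\xi_\eta$ denotes the other particles at time $\eta$, then
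\[
F\circ\widehat S-F=\bigl[g(S_\eta(\omega+\ell))-g(\omega+\ell)\bigr]-\bigl[g(\xi_\eta)-g(\xi)\bigr].
\]
By the Mecke formula, \eqref{eq:weight} and Lemma~\ref{lem:velocity}, the square of the first bracket has integral $\prec T^\delta\cE$ over $\cB_j$. If $s$ is the time of the only collision of $\ell$, the second bracket equals
\[
\bigl[g(S_{\eta-s}(V^+,\xi'))-g(\xi')\bigr]-\bigl[g(S_{-s}(V^-,\xi'))-g(\xi')\bigr].
\]
By the Mecke formula, the integral of its square over $\cB_j$ is at most the expected sum of the squares of this expression over all collisions in $[0,\eta]$ with $r\le2K$. By \eqref{eq:flux} and Lemma~\ref{lem:velocity} this is again $\prec T^\delta\cE$.

\smallskip\noindent\emph{Step 3: iteration.}
The function $F$ does not depend on $V$. Given $\xi$ and $\ell$, the condition on $V$ in $\cB_j$ has probability $p\ge ce^{-Mw^2}=cT^{-200/m^2}$. By Steps 1 and 2,
\[
\int_{\cB_j}F^2\,\rd\IP\,\rd\mu\le2E_{j+1}+(M\log T)^CT^\delta\cE .
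\]
Particles with $a>0$ are treated in the same way, with time and all velocities reversed. Configurations that are not sparse and particles with $|v|>K_1$ contribute $\prec T^{-50}$ to $E_j$. Hence
\[
E_j\le p^{-1}\bigl(4E_{j+1}+(M\log T)^CT^\delta\cE\bigr).
\]
Since $p^{-(m+1)}\le CT^{400/m}\le CT^\delta$, the lemma follows.
\end{proof}

Extend $\xi$ to a Poisson process in the whole plane, letting $g$ ignore the particles with $|x|<1$. Its law is then invariant under the spatial translations $\tau_y$.

\begin{lem}\label{lem:translation}
Let $d(y)=\|g\circ\tau_y-g\|_2$. Then $d(y)^2\prec(1+|y|)^2\,T^{4\delta}\cE$.
\end{lem}

\begin{proof}
Let $s=\eta w/(5K_1)$ and $|V|\le K$. The map $\phi_V(x,v)=(x+s(v-V),v)$ preserves the law of $\xi$. Let $\Lambda$ be the set of particles that meet the unit circle during this free motion. It has measure at most $1$. Apart from particles with $|x|\le1$ or $|v|>K_1$, both $\Lambda$ and $\phi_V\Lambda$ are contained in $\Sigma$.

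Since $\xi(\Lambda)=0$ with probability at least $1/e$, the Poincar\'e inequality on $\Lambda$ and Lemma~\ref{lem:removal} give
\[
\IE|g(\xi)-g(\xi\setminus\Lambda)|^2\le C\,\IE\int_\Lambda|D_\ell g|^2\,\rd\mu\prec T^{2\delta}\cE .
\]
The same bound holds for $g(\phi_V\xi)-g(\phi_V(\xi\setminus\Lambda))$. On the event $\xi(\Lambda)=0$ the map $\phi_V$ agrees with $S_s$, and the law of $\xi\setminus\Lambda$ has density at most $e$ with respect to that of $\xi$. Averaging over $V$ and using Lemma~\ref{lem:velocity}, we get $\IE|g(\phi_V\xi)-g(\xi)|^2\prec T^{2\delta}\cE$.

For two independent velocities this gives $\IE\,d(s(V-V'))^2\prec T^{2\delta}\cE$. The function $d$ is subadditive. Averaging $d(y)\le d(y')+d(y-y')$ over $|y'|\le s/\sqrt M$, we find $d(y)^2\prec T^{2\delta}\cE$ for every $|y|\le s/\sqrt M=\eta/(5mM)$. Subadditivity gives the general case.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:poincare}]
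Let $|y|\le2R$. By translation invariance, the Mecke formula and \eqref{eq:weight},
\[
\IE\int_{\tau_y\Sigma}|D_\ell g|^2\,\rd\mu=\IE\int_\Sigma|D_\ell(g\circ\tau_y)|^2\,\rd\mu\prec\IE\int_\Sigma|D_\ell g|^2\,\rd\mu+d(y)^2+T^{-50}\prec R^2T^{4\delta}\cE .
\]
Each point with $|x|\le R$ lies in $\tau_y\Sigma$ for a set of such $y$ of area at least $\eta w$. Integration over $y$ gives $\IE\int_{|x|\le R}|D_\ell g|^2\,\rd\mu\prec R^4T^{5\delta}\cE$. The Poincar\'e inequality and Lemma~\ref{lem:velocity} finish the proof.
\end{proof}

\subsection{Avoiding a given past}\label{sec:survival}
Put
\[
\fr(t)=\min\{\theta t,\ \kappa\sqrt t\}.
\]
We say that $(x,v)$ \emph{meets the envelope at time $t\in\IR$} if $|x+tv|\le1+\fr(|t|)$. Let $t_0$ be the least power of $2$ that is at least $T^\delta$, so that $t_0\ge M^2$, and let
\[
\bar n(t)=\log(t\,t_*)/\sqrt{\log M}.
\]
A set $Z\subset X$ is \emph{thin} if the following two conditions hold. The absolute constant $C_*$ is chosen large enough for the examples in Sections~\ref{sec:clean} and~\ref{sec:times}.
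\begin{itemize}
\item[(Z1)] For $t\ge1$ and $|y|\le10\kappa\sqrt t$, the set $\{v:(y-tv,v)\in Z\}$ has $\gamma$-measure at most $C_*\kappa^2/t$.
\item[(Z2)] Every $(x,v)\in Z$ satisfies $|x-sv|\le1+\theta s$ for some $s>0$.
\end{itemize}
A countable set $\cG\subset X$ is \emph{scattered} if the following hold.
\begin{itemize}
\item[(G1)] No element of $\cG$ meets the envelope at a time in $(0,t_0]$.
\item[(G2)] An element that meets the envelope at a time $t>t_0$ has speed at most $t^{-0.48}$.
\item[(G3)] For each power of two $t\in[t_0,T]$, the number of $(x,v)\in\cG$ with $|x+sv|\le10\kappa\sqrt t$, averaged over $s\in[t,3t]$, is at most $\bar n(t)$.
\end{itemize}
The elements of $\cG$ take no part in the dynamics. We say that the disc \emph{survives until $U$} if during $(0,U]$ it satisfies $|Q(t)|\le\fr(t)$, collides with no particle that started in $Z$, and touches no free path of an element of $\cG$.

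\begin{prop}\label{prop:survival}
Assume $\mathbf H(T)$. Let $\nu$ be a bump, $Z$ thin and $\cG$ scattered. For $1\le U\le T$, the $\IP_\nu$-probability $p(U)$ of survival until $U$ is at least $\frac12U^{-\delta}$.
\end{prop}

\begin{proof}
Suppose that $|Q(t)|\le\fr(t)$, and that the free path of some $(x,v)\in Z$ arrives at $Q(t)+n$ at time $t$. Taking the component along $n$ in (Z2) gives $1-\theta t-(t+s)\,v\cdot n\le1+\theta s$, that is, $v\cdot n\ge-\theta$. So the relative normal speed is at most $|V(t)|+\theta$. By (Z1) and the last statement of Lemma~\ref{lem:markov}, while the disc survives, collisions with particles from $Z$ have intensity at most
\begin{equation}\label{eq:rate}
C\kappa^2\,(|V(t)|+\theta)/(1+t).
\end{equation}
Put $\zeta=\delta/6$. Below, $t$ runs over the powers of $2$ that are smaller than $U$.

\smallskip\noindent\emph{Step 1: times up to $t_*$.}
We show that $p(\min\{U,t_*\})\ge1-\zeta$ by a union bound. Recall that $\log t_*\le2M^{1/50}$. By \eqref{eq:speed} and \eqref{eq:bump}, the speed exceeds $\theta$ before time $3t_*$ with probability at most $CMt_*e^{-\sqrt M/4}$. We discard this event. By Lemma~\ref{lem:LZ} with speed limit $1$ and $p=1000$, the bound $|Q|\le\fr$ then fails with probability at most $CM\kappa^{-1000}\log t_*$. By \eqref{eq:rate}, failure due to $Z$ has probability at most $C\kappa^2\theta\log t_*$. All three bounds tend to zero as $M\to\infty$.

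It remains to treat $\cG$, for $t_0\le t<t_*$. Let $\cB$ be the set of velocity paths on $[0,3t]$ which are bounded by $\theta$, and for which the disc touches a path from $\cG$ at a time $s\in[t,2t]$ with $|Q(s)|\le\fr(s)$. By (G1) and (G2) that path has speed at most $\theta$. For a further time $1/(2\theta)$ it therefore stays within distance $2$ of the center of the disc, and within $10\kappa\sqrt t$ of the origin.

Let $u$ be uniform in the disc of radius $a/\sqrt t$, where $a>0$. For $s\ge t$, the point $Q(s)+us$ lies within distance $2$ of a given point with probability at most $4/(a^2t)$. By (G3), the boosted path $V(\cdot)+u$ lies in $\cB$ with probability at most $C\theta\bar n(t)/a^2$. Lemma~\ref{lem:boost} now gives, for the best choice of $a$,
\[
\IP_\nu(V(\cdot)\in\cB)\le Ca+C\theta\bar n(t)/a^2\le C(\theta\bar n(t))^{1/3}\le CM^{-0.07}.
\]
The sum over $t$ is at most $CM^{-0.05}$, which completes this step.

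\smallskip\noindent\emph{Step 2: times beyond $t_*$.}
We claim that for $t\ge t_*$,
\begin{equation}\label{eq:recursion}
p(2t)\ge p(t)-\zeta\,p(t/2)-CMt^{-1/50}.
\end{equation}
Apply Lemma~\ref{lem:brownian} from time $t/2$ on, and put $Y(s)=Q(t/2)+B(s-t/2)$. Both survival until $t/2$ and the density of $\IP_\nu$ are $\cF_{t/2}$-measurable. So under $\IP_\nu$, and given survival until $t/2$, the process $B$ is still a Brownian motion independent of $\cF_{t/2}$. By \eqref{eq:bump} and Corollary~\ref{cor:LZ}(b), outside an event of probability $CMt^{-1/50}$ we have
\[
|Q-Y|\le\tfrac12t^{0.45}\ \text{ on }[t,2t],\qquad\int_t^{2t}|V|\le\theta t .
\]
Under these conditions we bound the three ways of failing during $(t,2t]$, given survival until $t/2$.

Since $|Q(t/2)|\le\kappa\sqrt{t/2}$, leaving the envelope requires $|B|$ to reach $\kappa\sqrt t/4$. This has probability at most $C\kappa^{-2}$. Integrating \eqref{eq:rate} for as long as $\int_t^s|V|\le\theta t$, we see that failure due to $Z$ has probability at most $C\kappa^2\theta$.

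For $\cG$, put $\varrho=t^{0.45}$, and let
\[
I=\sum_{(x,v)\in\cG}\int_t^{3t}\one_{\{|x+sv|\le10\kappa\sqrt t\}}\,\one_{\{|x+sv-Y(s)|\le\varrho\}}\,\rd s .
\]
The conditional density of $Y(s)$ is at most $C/t$, so (G3) gives $\IE[I\mid\cF_{t/2}]\le C\varrho^2\bar n(t)$. Failure due to $\cG$ implies that, at some time in $[t,2t]$, the process $Y$ is within $\varrho$ of a path from $\cG$ which meets the envelope at that time. Stop at the first such time. The path has speed at most $t^{-0.48}$, so in a further time $s'\in[\varrho^2,t^{0.96}]$ it moves by at most $\sqrt{s'}$. Hence it is then within $\varrho$ of $Y$ with probability at least $c\varrho^2/s'$. By the strong Markov property, the conditional expectation of $I$ at the stopping time is at least $c\varrho^2\log t$. Comparing the two bounds, the failure has probability at most
\[
C\bar n(t)/\log t\le C/\sqrt{\log M}.
\]
For large $M$ the three bounds add up to at most $\zeta$, which proves \eqref{eq:recursion}.

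We now show by induction that $p(2t)\ge(1-3\zeta)p(t)$ for $t\ge t_*$. Note that $1-3\zeta\ge2^{-\delta}$. Step 1 and the earlier cases give $p(t)\ge\frac12p(t/2)$ and $p(t)\ge\frac12t^{-\delta}$. In particular $CMt^{-1/50}\le\zeta p(t)$, and \eqref{eq:recursion} gives the next case. The proposition follows.
\end{proof}

\subsection{Clean states}\label{sec:clean}
Let $L=t_0^{10}$. A state is \emph{clean} if the following hold.
\begin{itemize}
\item[(C1)] $|V(0)|\le\frac1{2(M+1)}$, and $|Q(-s)|\le\fr(s)$ for $0\le s\le L$.
\item[(C2)] No particle that collided during $[-L,0]$ meets the envelope at a positive time.
\item[(C3)] There is no particle with $|x|\le t_0$ and $|v|\le L^{-1/4}$.
\end{itemize}
Let $\Phi$ be the indicator function of the clean states.

\begin{prop}\label{prop:clean}
Assume $\mathbf H(T)$. Then
\[
\IP\Bigl(\int_0^{T^{59\delta}}\Phi\circ S_s\,\rd s\le1\Bigr)\le T^{-20}.
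\]
\end{prop}

\begin{proof}
\emph{Step 1: clean states are not too rare.}
Let $Z_0$ be the set of particles that meet the envelope at a negative time. It satisfies (Z2). It also satisfies (Z1), because the velocities counted there obey
\begin{equation}\label{eq:slow}
|v|\le\sup_{s>0}\frac{10\kappa\sqrt t+1+\kappa\sqrt s}{t+s}\le\frac{12\kappa}{\sqrt t}.
\end{equation}
Apply Proposition~\ref{prop:survival} with this set, with $\cG=\emptyset$ and $U=L$, and with the bump centered at the origin. After time reversal, survival implies (C1) and (C2). By \eqref{eq:bump} these conditions have $\IP$-probability at least $cM^{-1}L^{-\delta}$. Condition (C3) fails with probability at most $Ct_0^2L^{-1/2}=Ct_0^{-3}$. Hence $\IE\Phi\ge1/t_0$.

Put $R=2K_1L$ and $\epsilon=T^{-47}$. Except with probability $O(\epsilon)$, the speed of the disc is at most $K$ on $[-L,0]$, and no particle with $|x|>R$ can reach it during that time. So the conditional expectation $\Phi'$ of $\Phi$, given $V$ and the particles with $|x|\le R$, satisfies $\IE|\Phi-\Phi'|\le C\epsilon$.

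\smallskip\noindent\emph{Step 2: an approximate Markov property.}
Let $\Pi$ be the conditional expectation given the core. For $0\le n\le T^{59\delta}$ put
\[
f_n=\exp\Bigl(-\int_L^{L+n}\Phi\circ S_s\,\rd s\Bigr),\qquad h_n=\Pi f_n,\qquad a(n)=\|h_n\|_2^2 .
\]
Let $0\le t\le L+1$. Let $Y\in[0,1]$ be a function of the core at time $0$ and of $(\Phi\circ S_s)_{L\le s\le t}$. We claim that
\begin{equation}\label{eq:approxmarkov}
\IE[Y\cdot f_n\circ S_t]=\IE[Y\cdot h_n\circ S_t]+O(\epsilon).
\end{equation}
Particles of $\In_K\cup\Out_K$ are too fast to matter in (C3). By (F) and \eqref{eq:speed}, resampling the particles in $\Out_K$ therefore changes $f_n$ with probability $O(\epsilon)$. Likewise, resampling those in $\In_K$ changes $Y\circ S_{-t}$ with probability $O(\epsilon)$. So in $\IE[Y\circ S_{-t}\cdot f_n]$ we may average $f_n$ first over the former particles and then over the latter. This proves \eqref{eq:approxmarkov}.

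\smallskip\noindent\emph{Step 3: decay of $a(n)$.}
The functions $h_n$ decrease with $n$. Let
\[
d_n=a(n)-a(n+L+1)+\epsilon .
\]
For $0\le t\le1$ we have $f_{n+t}\le f_n\circ S_t$. By \eqref{eq:approxmarkov}, $\IE[h_{n+t}\cdot h_n\circ S_t]\ge a(n+t)-C\epsilon$, and hence $\|h_n\circ S_t-h_{n+t}\|_2^2\le Cd_n$. By monotonicity $\|h_n-h_{n+t}\|_2^2\le d_n$. Thus
\begin{equation}\label{eq:nearinv}
\sup_{|t|\le1}\|h_n\circ S_t-h_n\|_2^2\le Cd_n .
\end{equation}

Next, $f_{n+L+1}\le f_1\cdot f_n\circ S_{L+1}$. Using \eqref{eq:approxmarkov} with $Y=h_{n+L+1}f_1$, we get
\[
a(n+L+1)\le\IE[h_{n+L+1}\,f_1\cdot h_n\circ S_{L+1}]+C\epsilon\le\tfrac12a(n+L+1)+\tfrac12\IE[f_1^2\cdot h_n^2\circ S_{L+1}]+C\epsilon .
\]
Since $f_1^2\le1-\frac12\int_L^{L+1}\Phi\circ S_s\,\rd s$, it follows that $\int_0^1\IE[\Phi\cdot h_n^2\circ S_t]\,\rd t\le Cd_n$. Together with \eqref{eq:nearinv} and Step 1, this gives $\IE[\Phi'h_n^2]\le Cd_n$.

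Let $\hat h_n$ be as in Proposition~\ref{prop:poincare}. That proposition and \eqref{eq:nearinv} give $\|h_n-\hat h_n\|_2^2\prec T^{45\delta}d_n$. As $\hat h_n$ is independent of $\Phi'$,
\[
t_0^{-1}\|\hat h_n\|_2^2\le\IE[\Phi'\hat h_n^2]\le2\IE[\Phi'h_n^2]+2\|h_n-\hat h_n\|_2^2\prec T^{45\delta}d_n .
\]
We conclude that $a(n)\le T^{47\delta}d_n$, that is,
\[
a(n+L+1)\le(1-T^{-47\delta})\,a(n)+\epsilon .
\]
After $\lceil T^{48\delta}\rceil$ iterations we reach an $n$ with $L+n\le T^{59\delta}$ and $a(n)\le T^{-46}$. Then $\IE f_n=\IE h_n\le T^{-23}$, and Markov's inequality finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:step}}\label{sec:proof}

Throughout this section $\mathbf H(T)$ is assumed.

\subsection{Coupling times}\label{sec:times}
A history is \emph{good} if it satisfies (C1) and (C2), if no known particle violates (C3), and if the following hold.
\begin{itemize}
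\item[(D1)] $|Q(-s)|\le s^{0.51}$ and $\int_{-s}^0|V|^2\le s$ for all $s\ge L$.
\item[(D2)] The set of known particles satisfies (G3) with $\bar n(t)/2$ in place of $\bar n(t)$.
\end{itemize}

\begin{lem}\label{lem:good}
For any two good histories, the union of their shadows is thin and the union of their sets of known particles is scattered. The probability that the state is clean but its history is not good is at most $T^{-19}$.
\end{lem}

\begin{proof}
First suppose only that (C1) and (D1) hold. Then $|Q(-s)|\le\theta s$ for all $s\ge0$, which gives (Z2). For (Z1), the part of the shadow cast during $[-L,0]$ is covered by \eqref{eq:slow}. For integers $i\ge L$ let $R_i=\int_{-i-1}^{-i}|V|$. A free path which is at $y$ at time $t$, and meets the disc during $[-i-1,-i]$, satisfies
\[
|y-(t+i)v-Q(-i)|\le1+R_i+|v| .
\]
Splitting according to the integer part of $|v|$, we see that these velocities have $\gamma$-measure at most an absolute constant times $(1+R_i)^2/(t+i)^2$. By (D1), $\sum_{L\le i<j}R_i^2\le j$. Summation by parts bounds the sum over $i$ by an absolute constant times $1/t$. This proves (Z1).

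Now let the history be good, and let a known particle meet the envelope at a time $t>0$. By (C2) its last collision was at a time $-s<-L$. Hence
\[
|v|\le\frac{2+s^{0.51}+\kappa\sqrt t}{t+s}\le(t+s)^{-0.48},
\]
which gives (G2). If $t\le t_0$, it also gives $|v|\le L^{-1/4}$ and $|x|\le1+\fr(t_0)+t_0|v|\le t_0$, contrary to (C3). So (G1) holds, and (G3) follows from (D2).

By Corollary~\ref{cor:LZ}(b) at dyadic times, (D1) fails with probability at most $2L^{-2/\delta}\le2T^{-20}$. For (D2), let $s\in[t,3t]$ and $\Lambda_s=\{|x+sv|\le10\kappa\sqrt t\}$. Let $N_s$ be the number of known particles in $\Lambda_s$, and let $Z$ be the shadow. The variable $\exp(\lambda\xi(\Lambda_s)-(e^\lambda-1)\mu(\Lambda_s))$ has mean $1$. Integrating out the unknown particles by Lemma~\ref{lem:markov} gives
\[
\IE\exp\bigl(\lambda N_s-(e^\lambda-1)\mu(\Lambda_s\cap Z)\bigr)=1 .
\]
If (C1) and (D1) hold, then $\mu(\Lambda_s\cap Z)\le C\kappa^4$ by (Z1). Take $\lambda=(50/\delta)\sqrt{\log M}$, so that $C\kappa^4e^\lambda\le\log t_*$. By Jensen's inequality in $s$ and Markov's inequality, the probability that (C1) and (D1) hold while (D2) fails at scale $t$ is at most
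\[
t_*\,e^{-\lambda\bar n(t)/2}\le t_0^{-25/\delta}\le T^{-25}.
\]
Summing over $t$ completes the proof.
\end{proof}

A \emph{coupling time} is the time of a $1$-strike such that the history just before it is good. For a good history, no particle that could make a $1$-strike lies in the shadow, because it has $v\cdot n\le-2$. By Lemma~\ref{lem:markov}, whenever the history is good, $1$-strikes occur with intensity $k(V,z)\,\rd z$ on $A_1$. By \eqref{eq:k} and (C1) we have $cM^2\le k\le CM^2$ there, so the total intensity lies between $c$ and $C$.

Let $\nu$ be the bump centered at $(\frac7{M+1},0)$. By (C1) its support is contained in $V^-+A_1$. Therefore, at a coupling time and given the history just before it,
\begin{equation}\label{eq:doeblin}
\text{the velocity $V^+$ has a density which is at least $c\,\nu$.}
\end{equation}

\begin{lem}\label{lem:waiting}
With $\IP$-probability at least $1-T^{-15}$, the speed is at most $K$ on $[0,T^2]$, and every subinterval of $[0,T^2]$ of length $T^{61\delta}$ contains a coupling time.
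\end{lem}

\begin{proof}
The bound on the speed is \eqref{eq:speed}. By Proposition~\ref{prop:clean}, except with probability $2T^{-18}$, the state is clean for at least unit time in each interval $[j,j+T^{59\delta}]$ with integer $j\in[0,T^2]$. By Lemma~\ref{lem:good}, except with probability $T^{-17}$, the times in $[0,T^2]$ at which the state is clean but the history is not good have measure at most $1$.

Outside these events, the intensity of coupling times has integral at least $cT^\delta$ over every subinterval of length $\frac12T^{61\delta}$. For a given interval, the probability that this integral is so large and yet no coupling time occurs is at most $\exp(-cT^\delta)$. A union bound over consecutive intervals of that length finishes the proof.
\end{proof}

\subsection{The coupling procedure}
Start from two independent equilibrium histories. Each system has its own clock. We repeat the following round.

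\smallskip\noindent\emph{(i) Waiting.} Run the systems independently, each until just before its next coupling time.

\smallskip\noindent\emph{(ii) Matching.} By \eqref{eq:doeblin}, the two strikes can be coupled so that, with probability $c$, the outgoing velocities of the discs are equal and have law $\nu$. Otherwise the round ends.

\smallskip\noindent\emph{(iii) Common motion.} Take the present position of each disc as its origin. Let $Z_1,Z_2$ be the two shadows and $\cG_1,\cG_2$ the two sets of known particles. Let $\xi$ be a new Poisson process of intensity $\mu$, and give system $i$ the gas $\cG_i\cup(\xi\setminus Z_i)$. Consider also a reference system which has the same disc velocity and the gas $\xi$. Its law is $\IP_\nu$.

The three discs move identically until the reference disc collides with a particle from $Z_1\cup Z_2$ or touches a free path from $\cG_1\cup\cG_2$. If this happens within time $T$, the round ends at that moment, and each system performs its own collision, if it has one. Otherwise the round is \emph{successful}, and no further rounds are made.

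\smallskip
By Lemma~\ref{lem:markov}, the gas given to each system in (iii) has the correct conditional law. The end of an unsuccessful round is a stopping time for the reference system. Up to that time $\xi$ has been examined only on the free paths that meet the common trajectory. By the last statement of Lemma~\ref{lem:markov}, given everything revealed so far, the unknown particles of each system are again Poisson off that system's shadow. They may therefore be sampled anew for the next round. Thus each system has its correct law.

\subsection{Bookkeeping}
By Lemma~\ref{lem:good}, the set $Z_1\cup Z_2$ is thin and $\cG_1\cup\cG_2$ is scattered. The two particles that have just struck do not affect this, since they leave with radial speed at least $2$. Proposition~\ref{prop:survival} shows that each round is successful with conditional probability at least $cT^{-\delta}$, whatever happened before. So more than $T^{2\delta}$ rounds are needed with probability at most $\exp(-cT^\delta)$.

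Apply Lemma~\ref{lem:waiting} to each system. With probability at least $1-T^{-10}$, a successful round is completed before time $T^2$ on both clocks, both speeds are at most $K$ until then, and each system has spent a total time of at most $T^{63\delta}$ in stage (i). Cutting out these waiting periods leaves identical velocity paths on $[0,T]$. This is the first assertion of Theorem~\ref{thm:memory}.

On the same event the positions satisfy $\sup_{t\le T}|Q^1(t)-Q^2(t)|\le4KT^{63\delta}$. Off this event we use $\|Q^*(T)\|_4\le CT$. Given the initial history of the first system, the second trajectory has the unconditional law of $Q$. Hence
\[
W(T)\le4KT^{63\delta}+CT\cdot T^{-10/4}\le T^{100\delta}=T^\alpha .
\]
This proves Theorem~\ref{thm:step}.\qed

\section{Completing the proofs}\label{sec:completion}

\begin{proof}[Proof of Theorem~\ref{thm:BM}]
Apply Theorem~\ref{thm:memory} with $\alpha=\frac1{10}$, and fix $M$. Then $\mathbf H(t)$ holds for every $t$. By \eqref{eq:doubling}, $\sigma(2^j)$ converges to a limit $\sigma_\infty$, with error $O(2^{-0.4j})$. By \eqref{eq:lower}, $\sigma_\infty>0$.

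For large $t$ let $b$ be the power of $2$ in $[t^{3/4},2t^{3/4})$, and let $m=\lfloor t/b\rfloor$. By \eqref{eq:blocks} and Corollary~\ref{cor:LZ}(a),
\[
\bigl|\,\|Q(t)\|_2-\sqrt m\,\|Q(b)\|_2\bigr|\le mW(b)+Cb^{0.501}=O(t^{0.38}).
\]
Hence $\sigma(t)=\sigma_\infty+O(t^{-0.12})$, and $D=\sigma_\infty^2/2$.

Multiply the Brownian motion of Lemma~\ref{lem:brownian} by $\sigma_\infty/\sigma(t^{3/4})=1+O(t^{-0.09})$. The supremum of the resulting change on $[0,t]$ is $O(t^{0.41})$ in $L^2$. This gives the last assertion of the theorem, and with it the convergence under $\IP$.

Finally, let the initial law have a density $q$ with respect to $\IP$. The law of the trajectory is unchanged if $q$ is replaced by $\IE[q\mid\bigvee_s\cF_s]$, which is the $L^1$ limit of $\IE[q\mid\cF_s]$. So we may assume that $q$ is $\cF_s$-measurable for some fixed $s$. By stationarity, $Q(s+\cdot)-Q(s)$ is approximated as above by a Brownian motion independent of $\cF_s$. This is still a Brownian motion under $q\,\rd\IP$, and the probability of the exceptional event still tends to zero. The shift by $s$ disappears in the scaling limit.
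\end{proof}

\appendix
\section*{Appendix. Proofs}

\begin{proof}[Proof of Lemma~\ref{lem:flux}]
Existence and stationarity are standard; see \cite{DGL,ST87,Spohn}. We recall the argument together with the formulas. Consider first a large torus with a Poisson number of particles. For each number of particles the system is a semi-dispersing billiard. It is almost everywhere defined, preserves Liouville measure, and has finitely many collisions in bounded intervals.

Divide $(0,t]$ into $2^j$ equal intervals, and count only the collisions that are alone in their interval. By stationarity and the Mecke formula, their contribution is an integral over a state and an added particle at the start of the interval. Transport both by free motion to the time of collision. This gives the right side of \eqref{eq:flux}, with the sign $-$, restricted to the data for which there is no other collision in the interval. Monotone convergence as $j\to\infty$ gives \eqref{eq:flux}, and time reversal gives the other sign. If the speed exceeds $K$, it does so initially or just after a collision. By \eqref{eq:flux} this has probability at most $C(1+t)\,\IE[(1+|V|)\one_{\{|V|>K\}}]$, which gives \eqref{eq:speed} uniformly in the size of the torus.

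Up to time $t$, and until the speed exceeds $K$, only particles in the set
\[
\Lambda(t,K)=\{(x,v)\in X:\ |x|\le1+t(|v|+K)\}
\]
can reach the disc, and this set has finite measure. With probability tending to $1$ as the torus grows, the periodic gas and the planar gas can be coupled to agree on it, and the stopped evolutions then agree. Letting the size of the torus and then $K$ tend to infinity defines the planar flow, and gives its stationarity and \eqref{eq:speed}. The proof of \eqref{eq:flux} then applies in the plane without change.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:markov}]
We use the strong Markov property of Poisson processes \cite[Appendix~A]{LPY}. Suppose that a measurable random set $\mathcal Z(\xi)$ contains finitely many points of $\xi$, and does not change when $\xi$ is modified outside it. Then, given $\xi\cap\mathcal Z$, the process $\xi\setminus\mathcal Z$ is Poisson with intensity $\mu$ restricted to the complement of $\mathcal Z$.

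Let $\mathcal Z$ be the set of particles whose free paths meet the disc during $[-s,0]$. Particles outside $\mathcal Z$ do not influence the disc during this time, so the property applies. Letting $s\to\infty$ and using martingale convergence proves the first statement at time $0$.

For a later stopping time, apply the property to the unknown particles, or to all of $\xi$ if the history is recorded from time $0$ only. Take for $\mathcal Z$ the free paths that meet the disc between time $0$ and the stopping time. The remaining particles move freely, and free motion and translations preserve $\rho\gamma(v)\,\rd x\,\rd v$. This proves the first statement in general.

The same argument shows that the compensator of the new collisions is the restriction of $\mu$ to the free paths met for the first time. By the change of variables $x+sv=Q(s)+n$, this measure is $\one_{\{(n,v)\notin Z\}}\,\rd\lambda^-_{V(s)}\,\rd s$.
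\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:boost}]
The argument is a Poisson version of an inequality of O'Donnell and Servedio \cite{OS}. Let $\Psi$ be a functional of $(V(s))_{0\le s\le t}$ with $|\Psi|\le1$. By truncation we may assume that $\Psi$ vanishes on paths whose speed exceeds some $K'$. Then $\Psi$ depends only on $V$ and the particles in $\Lambda=\Lambda(t,K')$.

Adding $u$ to all initial velocities adds $u$ to $V(\cdot)$. Let $\nu$ be the initial density of $V$, either a bump or $\gamma_M$. Differentiating the likelihood ratio on $\Lambda$ and using the Mecke formula, we find that the derivative of $\IE_\nu\Psi(V(\cdot)+u)$ with respect to $u_1$ at $u=0$ is
\[
-\int\partial_1\nu(V)\,\IE[\Psi\mid V]\,\rd V+\IE_\nu\int_\Lambda v_1\,D_\ell\Psi\,\rd\mu(\ell).
\]
The first term is at most $CM\le C\sqrt t$ in absolute value.

For the second, let $t_\ell$ be the first positive time at which the free path of $\ell$ meets the disc, and put $H(\omega,\ell)=v_1\one_\Lambda(\ell)\one_{\{t_\ell\le t\}}$. Since $D_\ell\Psi=0$ when $t_\ell>t$, the second term equals $\IE_\nu[\Psi I]$, where
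\[
I=\sum_{\ell\in\xi}H(\omega-\ell,\ell)-\int H(\omega,\ell)\,\rd\mu(\ell).
\]
Expanding the square by the Mecke formula gives
\[
\IE_\nu I^2=\IE_\nu\int H^2\,\rd\mu+\IE_\nu\iint D_{\ell'}H(\omega,\ell)\,D_\ell H(\omega,\ell')\,\rd\mu(\ell)\,\rd\mu(\ell').
\]
The last integrand vanishes: if $t_\ell\le t_{\ell'}$, then adding $\ell'$ does not change $t_\ell$. The first term is at most
\[
\IE_\nu\int_0^t\!\!\int v_1^2\,\rd\lambda^-_{V(s)}\,\rd s\le C\int_0^t\bigl(1+\IE_\nu|V(s)|\bigr)\,\rd s\le Ct,
\]
because $\IE_\nu|V(s)|\le1+CM\,\IE[|V|\one_{\{|V|>1\}}]\le C$. So the derivative is at most $C\sqrt t$ in absolute value, and the same holds for $u_2$. Applying this bound to the functionals $\Psi(\cdot+u)$ and integrating in $u$ proves the lemma.
\end{proof}

\end{document}
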